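\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,framed}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\proc}[1]{\textnormal{\texttt{#1}}}

\title{Deterministic Fully Dynamic Set Cover:\\ An Optimal Approximation Without Maximality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In fully dynamic set cover, elements are inserted and deleted over time, at most $n$ are present at once, and each belongs to at most $f$ sets. We give a \emph{deterministic} algorithm whose approximation ratio is \emph{exactly} $f$ and whose amortized update time is $(\log n)^{O(\log f)}$. For every fixed $f$, the time is polylogarithmic and the ratio is optimal under the unique games conjecture. Together with the known dynamic greedy algorithm, this gives update time $f\cdot 2^{O((\log\log n)^2)}$ for all $f$. The same bounds hold for polynomially bounded weights, with the cover accessed through queries.

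\medskip
Previously, ratio $f$ was achieved by the $O(f^2)$-time algorithm of Assadi and Solomon [ESA'21], which is randomized, unweighted, and needs an oblivious adversary. The fast algorithms for general $f$ that tolerate an adaptive adversary have ratio $(1+\eps)f$ and pay a polynomial in $1/\eps$.

\medskip
Our algorithm maintains no maximal matching, either integral or fractional. Its dual solution leaves part of the cover unpaid for. A dynamic coloring then identifies sets that can be dropped from the cover, and their cost makes up the difference.
\end{abstract}

\section{Introduction}

An instance of set cover consists of $m$ sets with positive costs over a universe of $n$ elements, and asks for a cheapest family of sets that covers the universe. Let $f$ bound the number of sets that contain any one element. The primal-dual method gives an $f$-approximation in linear time, and for fixed $f$ no smaller constant is achievable in polynomial time under the unique games conjecture~\cite{KR08}.

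In the fully dynamic problem~\cite{BHI15,GKKP17}, the sets are fixed and the cover has to be maintained while elements come and go. Writing $C$ for the ratio of the largest cost to the smallest, the main amortized bounds are as follows.
\begin{itemize}
\item Ratio $(1+\eps)f$ can be maintained deterministically in time $O(f\log(Cn)/\eps^2)$~\cite{BHN19}. Following~\cite{BHNW21}, Bukov, Solomon and Zhang~\cite{BSZ25} obtained $O(f\log f/\eps+f/\eps^3+f\log C/\eps^2)$ deterministically, and $O_{\eps,C}(f\log^*f)$ in expectation against an adaptive adversary.
\item Ratio $(1+\eps)\ln n$ can be maintained deterministically in time $O(f\log n/\eps^5)$~\cite{SU23}.
\item Ratio exactly $f$ can be maintained in expected time $O(f^2)$, for unit costs and against an \emph{oblivious} adversary, by the algorithm of Assadi and Solomon~\cite{AS21}.
\end{itemize}
One thus has to choose between the static ratio and robustness to updates that depend on earlier outputs. Making the $\eps$ in the first item disappear by integrality requires $\eps<1/(f\cdot\OPT)$, and hence polynomial update time. The ratio in the third item comes from a maximal matching in a hypergraph of rank $f$. Already for graphs, the fastest deterministic algorithm for maximal matching that we know of in the literature takes time $|V|^{1/2+o(1)}$~\cite{CKS26}, improving on~\cite{BBKS25}.

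\paragraph{Our Result.} We show that ratio $f$ needs neither randomization nor an oblivious adversary.

\begin{theorem*}[\textbf{Informal}]
An exact $f$-approximate set cover can be maintained deterministically in amortized update time $(\log n)^{O(\log f)}$, and also in amortized update time $f\cdot 2^{O((\log\log n)^2)}$.
\end{theorem*}

The second bound is within a quasi-polylogarithmic factor of the time needed to read an update. For constant $f\ge3$ we are not aware of any earlier algorithm with ratio $f$ and subpolynomial update time against an adaptive adversary, even a randomized one. The formal statements are Theorems~\ref{thm:main} and~\ref{thm:allf}.

\paragraph{Weights and limitations.} For unit costs the cover is stored explicitly. For polynomially bounded costs the same bounds hold, but the cover is accessed by membership queries or listed in time linear in its size; storing it explicitly costs an extra factor of $C$. All bounds are amortized. In contrast to~\cite{AS21}, they depend on $n$, and we do not obtain a maximal matching. Whether ratio $f$ is possible deterministically in $O(f)$ time is not settled here.

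\paragraph{Related work.} Several ingredients are borrowed. Subtracting a dual solution from the costs and recursing is the local-ratio method~\cite{BE85}, and geometrically spaced dual weights are standard in dynamic set cover~\cite{BHI15,BHN19}. Using a coloring to improve a rounded cover goes back to the static algorithms of Hochbaum~\cite{Hoc83} and Krivelevich~\cite{Kri97}. Our procedure \proc{recolor} and its potential function are a weighted version of the deterministic dynamic coloring of Bhattacharya, Chakrabarty, Henzinger and Nanongkai~\cite[Section~4]{BCHN18}. We prove everything we use from these works. Recent results on worst-case recourse~\cite{BCP26,BCFP26} address a different measure and do not give ratio $f$.

\subsection{Technical overview}

View sets as vertices and elements as hyperedges. A dual solution puts weights on hyperedges so that the load of each vertex is at most its cost. The total load is at most $f\cdot\OPT$, so a cover made of fully loaded vertices has ratio $f$. The trouble is that a deletion leaves $f$ vertices slightly underloaded, and repairing any of them may require a scan of all its hyperedges.

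\paragraph{Dropping a color class.} We allow underloaded vertices in the cover. Suppose every vertex is loaded to within a $1/K$ fraction of its cost, and is given one of $K$ colors. Then the most expensive color class costs at least the total unpaid amount. We can drop this class provided that no hyperedge is monochromatic. So only monochromatic hyperedges need attention, and these are about a $1/K$ fraction of the hyperedges at each vertex. We use all scales $K$ at once: a color is a string, and the more fully a vertex is loaded, the longer the prefix of its string that counts. The work at a vertex is then proportional to the amount by which its load has moved.

\paragraph{Levels.} To limit the damage done by a deletion, the dual solution is built in levels. A level uses weights in a range $[w,W]$ with $W/w$ polynomial in $f$ and $\log n$. It hands the hyperedges that it cannot settle, and the unpaid costs, to a level with larger weights. Each level amplifies the total change that it receives, but the weights grow faster than this amplification.

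\paragraph{Stars.} Colors do not help with a hyperedge that contains only one nearly paid vertex. A vertex with many such hyperedges becomes a \emph{center}, and pays the rest of its cost by raising their weights. This changes the costs that the other endpoints see at later levels. Those endpoints may themselves be centers there. If centers were kept exactly paid, an arbitrarily small change could therefore branch by a factor of $f-1$ at every level.

\paragraph{Stopping the branching.} We let centers ignore tiny changes, which means that centers must be droppable too. To drop a center we have to add other endpoints of its hyperedges to the cover. If these endpoints are loaded to a $2^{-g}$ fraction of their costs, their otherwise unused loads support a tolerance of about $2^{-g}w$. A small tolerance thus comes with a hyperedge whose other endpoints are all very lightly loaded, and these cannot become centers until the weights have grown by about $2^g$. Corrections are sent along that hyperedge. Each time a change is passed on, the logarithm of its relative smallness grows by a constant factor. In effect it branches only $O(\log\log n)$ times, which accounts for the bound $f^{O(\log\log n)}=(\log n)^{O(\log f)}$.

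\section{Preliminaries}

\paragraph{Hypergraph Formulation of Set Cover.} The sets form a fixed vertex set $V$ with integer costs $c(v)\in[1,C]$. Each element is the hyperedge consisting of the sets that contain it. Parallel hyperedges are allowed. The hypergraph starts empty and never has more than $n$ hyperedges; the bounds $n$, $C$ and $f\ge2$ are known. A \emph{cover} is a set of vertices that meets every hyperedge.

We assume that every hyperedge has at least two vertices. To arrange this, replace each hyperedge $\{v\}$ by $\{v,v'\}$, where $v'$ is a copy of $v$ with the same cost, and report $v$ whenever $v$ or $v'$ is chosen. This preserves $\OPT$ and does not increase the cost of a cover.

\paragraph{Notation.} For weights $z_e\ge0$ on hyperedges, the \emph{load} of $v$ is $z(v):=\sum_{e\ni v}z_e$. The weights form a \emph{packing} if $z(v)\le c(v)$ for all $v$. For $U\subseteq V$ we write $c(U)$ and $z(U)$ for the sums over $U$. Logarithms are in base two. Weak duality gives the following.

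\begin{fact}\label{fact:dual}
Every packing $z$ satisfies $z(V)\le f\sum_e z_e\le f\cdot\OPT$.
\end{fact}

\begin{assumption}\label{as:empty}
The sequence has $T$ updates and ends with an empty hypergraph.
\end{assumption}
This is only for the analysis: appending deletions at most doubles $T$ and cannot decrease the running time.

\paragraph{Dynamic Instances.} Our levels see changing costs as well as changing hyperedges. A \emph{dynamic instance} is a sequence $(E_t,c_t)_{t=0}^T$ with $E_0=E_T=\emptyset$ and costs in $[0,C]$. Step $t$ is given as a list of insertions, deletions and cost changes. The instance is \emph{$w$-spread} if $c_t(v)\ge w\cdot\deg_{E_t}(v)$ for all $t$ and $v$.

\begin{definition}[\textbf{Volume}]
Let $H_t$ be a set of vertices of least $c_{t-1}$-cost that meets all but at most one of the hyperedges deleted in step $t$. The volume of the instance is
\[
\vol:=\sum_{t=1}^T\Big(\|c_t-c_{t-1}\|_1+c_{t-1}(H_t)\Big).
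\]
\end{definition}
The original update sequence has volume $0$.

\section{An Algorithm for a Single Level}\label{sec:level}

Set $L:=\lceil\log(128fnC)\rceil+1$. Let $b$ be the smallest power of two that is at least $4L$. Let $\sigma$, and then $\delta$, be the largest powers of two with
\[
\sigma\le\frac1{16L^3},\qquad \delta\le\frac{\sigma}{66fb^2},
\qquad\text{and let}\quad \kappa:=\frac{\sigma}{8b}.
\]
A level has two more parameters $w\le W$, both powers of two, with $1/(2n)\le w\le C$. Its \emph{quantum} is $q:=\delta w/2$; note that $2q\le\kappa w$. The notation $O^*(\cdot)$ hides a factor $(fL)^{O(1)}$ that does not depend on $w$ or $W$.

The input to the level is a $w$-spread dynamic instance $(E,c)$. The level maintains a packing $z$, a label for each vertex, and an output instance $(E',c')$.

\subsection{Depths, Colors and Centers}

Every $e\in E$ has a \emph{main weight} $y_e\in[w,W]$, which is a multiple of $q$. The \emph{residual} of $v$ is $r(v):=c(v)-y(v)$. Every vertex also has:
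\begin{itemize}
\item a \emph{depth} $k(v)\in\{0,\dots,L\}$, which determines its \emph{scale} $s(v):=c(v)b^{-k(v)}$;
\item a \emph{color} $\pi(v)\in\{1,\dots,b+2\}^L$, whose first $k(v)$ symbols are the \emph{prefix} of $v$;
\item a bit that says whether $v$ is a \emph{center};
\item an estimate $\eta(v)$ of the ratio $y(v)/c(v)$, where the ratio is taken to be $0$ if $y(v)=0$.
\end{itemize}
Initially all depths and estimates are $0$, all colors are equal, and there are no centers.

Call a vertex \emph{deep} if its depth is positive. A hyperedge is \emph{separated} if it contains two deep vertices with different prefixes (strings of different lengths are different). Otherwise it is \emph{active}. An active hyperedge is \emph{lonely at $v$} if $v$ is its only deep vertex, and \emph{monochromatic} if it has at least two deep vertices. Let $h(v,e):=y_e$ if $e$ is lonely at $v$ and $h(v,e):=0$ otherwise, and let $h(v):=\sum_e h(v,e)$. Finally, for $0\le k\le L$,
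\[
A_k(v):=\sum_{e\ni v}y_e\cdot\big|\{u\in e\setminus\{v\}:\pi(u)\text{ and }\pi(v)\text{ agree on their first $k$ symbols}\}\big|.
\]

\subsection{Data Structures}

We store all the quantities above and the type of each hyperedge. For each $v$ and $k$ we keep a list of the pairs $(e,u)$, with $u\neq v$ both in $e$, for which the longest common prefix of $\pi(u)$ and $\pi(v)$ has length exactly $k$. Since $y_e\ge w$, at most $A_k(v)/w$ pairs contribute to $A_k(v)$, and the lists let us enumerate them.

Each vertex also keeps lists of its active hyperedges and of the hyperedges on which each kind of weight can still be raised or lowered. It keeps its lonely hyperedges in a heap, with
\[
\mathrm{key}(e):=\max_{u\in e\setminus\{v\}}\eta(u)
\]
and ties broken in a fixed order. The conditions in the procedures below are tested only at vertices and hyperedges whose data have changed.

\subsection{The Update Algorithm}

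A step first applies all the given deletions, cost changes and insertions. An inserted hyperedge gets $y_e=w$. The rest of the step has three parts.

\subsubsection{Part 1: the main weights}

We repeatedly run the first of the following five procedures that applies anywhere, until none applies.

\begin{framed}
\noindent\textbf{1. Procedure $\proc{trim}(v)$.} Applies if $r(v)<0$. Lower $y_e$ by $q$ for some $e\ni v$ with $y_e>w$.

\smallskip
\noindent\textbf{2. Procedure $\proc{recolor}(v)$.} Applies if $A_k(v)>fc(v)b^{-k}$ for some $k\ge1$. Take the least such $k$. For $j=k,\dots,L$ in turn, choose the $j$-th symbol of $\pi(v)$ so as to minimize $A_j(v)$.

\smallskip
\noindent\textbf{3. Procedure $\proc{move}(v)$.} If $k(v)<L$ and $r(v)<\sigma s(v)/(2b)$, increase $k(v)$ by one. If $k(v)>0$ and $r(v)\ge\sigma s(v)$, decrease $k(v)$ by one.

\smallskip
\noindent\textbf{4. Procedure $\proc{toggle}(v)$.} A non-center with $h(v)>32b\,s(v)$ becomes a center. A center with $h(v)\le16b\,s(v)$ stops being one.

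\smallskip
\noindent\textbf{5. Procedure $\proc{raise}(e)$.} Applies if $e$ is active, contains no center, and has $y_e<W$. Increase $y_e$ by $q$.
\end{framed}

The hyperedge needed by \proc{trim} exists because the input is $w$-spread.

\begin{claim}\label{clm:residual}
Suppose that Procedures 1--4 do not apply. Let $v$ be a non-center whose active hyperedges have total main weight $Y$. Then $r(v)\ge\delta Y$.
\end{claim}
\begin{proof}
If $k(v)=0$ then $Y\le c(v)=s(v)$. Otherwise the monochromatic hyperedges at $v$ weigh at most $A_{k(v)}(v)\le fs(v)$, and the lonely ones at most $32bs(v)$. In both cases $Y\le33fb\,s(v)$.

We may assume $Y>0$, so that $Y\ge w$. Then $k(v)<L$, since depth $L$ would give $s(v)\le Cb^{-L}\le w/(64fb)$. As \proc{move} does not apply, $r(v)\ge\sigma s(v)/(2b)\ge\delta Y$.
\end{proof}

In particular, every vertex of $e$ has residual at least $\delta w=2q$ just before $\proc{raise}(e)$, and at least $q$ just after it.

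\begin{claim}\label{clm:recolor}
Let $\Psi:=\frac12\sum_v\sum_{j\ge1}A_j(v)$. Suppose $\proc{recolor}(v)$ starts at position $k$, and let $\theta:=fc(v)b^{-(k-1)}$. Then $w\le A_{k-1}(v)\le\theta$, and $\Psi$ drops by at least $\theta/(b(b+1))$.
\end{claim}
\begin{proof}
We have $A_{k-1}(v)\le\theta$ by the minimality of $k$, or, if $k=1$, because $y(v)\le c(v)$. Also $A_{k-1}(v)\ge A_k(v)>0$, so it is at least $w$.

Before the call, $\sum_{j\ge k}A_j(v)>\theta/b$. Each greedy choice ensures $A_j(v)\le A_{j-1}(v)/(b+2)$, so afterwards the sum is at most $\theta/(b+1)$. Every pair of vertices is counted from both sides, so $\Psi$ changes by exactly the change in this sum.
\end{proof}

These claims show that Part 1 terminates. All trims of a step precede its raises, so there are finitely many of both. While the weights stay fixed, there are finitely many recolorings, then at most $L$ moves per vertex, and then at most one toggle per vertex.

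\subsubsection{Part 2: paying for the centers}

First we \emph{refresh} the estimates: if $y(v)/c(v)\notin[\eta(v)/2,2\eta(v)]$, we set $\eta(v)$ to this ratio. Every vertex that lies in a hyperedge now has $2^{1-L}\le w/C\le\eta(v)\le1$.

A center $v$ has $h(v)>0$, so it is deep and has a lonely hyperedge. Its \emph{target} $e(v)$ is its lonely hyperedge of least key. Its \emph{window} is the integer $g(v)\in\{1,\dots,L\}$ with
\begin{equation}\label{eq:window}
2\cdot2^{-g(v)}\le\mathrm{key}(e(v))<4\cdot2^{-g(v)},
\end{equation}
and its \emph{tolerance} is $\tau(v):=2^{-g(v)}q$. A center pays its residual with two further kinds of weight.

\begin{framed}
\noindent\textbf{Procedure \proc{coarse-push}.} The \emph{coarse weight} $x_{v,e}$ is a nonnegative multiple of $q$. Its \emph{limit} is $q\lfloor\kappa h(v,e)/q\rfloor$ if $v$ is a center, and $0$ otherwise. Lower every coarse weight that exceeds its limit to that limit. For each center let $d(v):=r(v)-\sum_e x_{v,e}$. While $d(v)<0$, lower some $x_{v,e}$ by $q$. While $d(v)>2q$, raise some $x_{v,e}$ by $q$, within its limit.

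\smallskip
\noindent\textbf{Procedure \proc{fine-push}.} Each center $v$ keeps one \emph{fine weight} $\varphi(v)$, placed on $e(v)$; it is removed when $v$ stops being a center. Set $\varphi(v):=\max\{0,d(v)-\tau(v)/2\}$ in the following two cases, and leave it unchanged otherwise.
\begin{itemize}
\item \textbf{Reset:} $v$ was not a center after the previous step, or one of $y(v)$, $\sum_e x_{v,e}$, $e(v)$, $g(v)$ differs from its value after that step.
\item \textbf{Correction:} there is no reset, but $c(v)$ differs by more than $\tau(v)/2$ from its value at the last reset or correction of $v$.
\end{itemize}
\end{framed}

There is always room for \proc{coarse-push}, because the limits of a center sum to at least $\kappa h(v)/2>\sigma s(v)>r(v)$. Between two settings of $\varphi(v)$, the value $d(v)$ changes only through $c(v)$, and by at most $\tau(v)/2$. Hence, after every step, each center satisfies
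\begin{equation}\label{eq:lag}
0\le\varphi(v)\le2q\qquad\text{and}\qquad0\le d(v)-\varphi(v)\le\tau(v).
\end{equation}

\subsubsection{Part 3: the output}

Let $z_e$ be the sum of the main, coarse and fine weights on $e$. The output instance is
\[
E':=\{e\in E: e\text{ is active and contains no center}\},\qquad
c'(v):=\begin{cases}0&\text{if $v$ is a center,}\\ c(v)-z(v)&\text{otherwise,}\end{cases}
\]
and the level reports its net change in the step. Labels are assigned as follows.
\begin{itemize}
\item A vertex of depth $0$ has label $*$.
\item A deep non-center has label $(0,\omega)$, where $\omega$ is its prefix.
\item A center has label $(g(v),\omega)$, where $\omega$ consists of the first $k^*$ symbols of $\pi(v)$ and $k^*$ is the least integer with $fc(v)b^{-k^*}<w$. Here $1\le k^*\le L$, since $w\le c(v)\le C$.
\end{itemize}
The \emph{share} of a label is $\mu(*):=1$ and $\mu(g,\omega):=\sigma2^{-g}b^{-|\omega|}$.

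\section{The Analysis of a Single Level}

\subsection{What a Level Guarantees}

\begin{lemma}\label{lem:level}
After every step the following hold.
\begin{enumerate}[label=(\roman*)]
\item The weights $z$ form a packing with $z_e\le2W$, and $c'(v)\ge(\delta W/2)\deg_{E'}(v)$ for all $v$.
\item A vertex with label $\lambda$ has $c(v)-z(v)\le\mu(\lambda)c(v)$. A vertex of cost $0$ has label $*$.
\item Every $e\in E\setminus E'$ contains either (a) two vertices with different labels, neither of them $*$, or (b) a center $v$ and a vertex $u$ with label $*$ such that $z(u)\ge2^{-g(v)}c(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The coarse and fine weights on $e$ total at most $\kappa y_e+2q\le2\kappa y_e$, so $z_e\le2W$. These weights load only their own center and vertices of depth $0$. A center has $c(v)-z(v)=d(v)-\varphi(v)\ge0$. A vertex of depth $0$ receives at most $2\kappa c(v)=\sigma c(v)/(4b)\le r(v)/2$ from them. So $z$ is a packing, and every non-center has $c'(v)\ge r(v)/2$. Since \proc{raise} does not apply, all hyperedges of $E'$ have $y_e=W$. Claim~\ref{clm:residual} now gives the bound on $c'(v)$ for non-centers, and centers have degree $0$ in $E'$.

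(ii) A deep vertex has $0\le r(v)<\sigma c(v)b^{-k(v)}$. This gives the bound for deep non-centers and shows that deep vertices have positive cost. For a center, the minimality of $k^*$ gives $\sigma c(v)b^{-k^*}\ge\sigma w/(fb)\ge q$. By~\eqref{eq:lag}, $c(v)-z(v)\le2^{-g(v)}q\le\mu(\lambda)c(v)$.

(iii) A center $v$ never has the same label as another vertex of one of its hyperedges, for that would give $A_{k^*}(v)\ge w>fc(v)b^{-k^*}$ and \proc{recolor} would apply. So (a) holds if $e$ contains a center and another deep vertex. If $e$ contains no center, then it is separated and (a) holds again. In the remaining case $e$ is lonely at a center $v$. Its key is at least that of $e(v)$, so by~\eqref{eq:window} some $u\in e\setminus\{v\}$ has $y(u)/c(u)\ge\eta(u)/2\ge2^{-g(v)}$. This is (b).
\end{proof}

\subsection{Charging the Changes to the Volume}

Let $\Gamma:=\vol+WT$, where $\vol$ is the volume of the input. The \emph{variation} of a quantity is the sum of the absolute values of all its changes, including those inside a step. The \emph{motion} of $v$ is the variation of $c(v)$ plus that of $y(v)$.

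\begin{claim}\label{clm:motion}
The main weights have total variation $O(f\Gamma)$, counting insertions and deletions. The vertices have total motion $O(f^2\Gamma)$. There are at most $2\Gamma/w$ insertions and deletions.
\end{claim}
\begin{proof}
Before step $t$ the main weights form a packing, so the hyperedges deleted in that step weigh at most $c_{t-1}(H_t)+W$. Deletions thus remove weight at most $\Gamma$ in total. Each removes at least $w$, and there are as many insertions as deletions. This gives the last assertion.

To bound the trims, consider $\sum_v\min\{y(v),\max\{0,q-r(v)\}\}$, which starts at $0$ and is nonnegative. No term grows when a weight is lowered or deleted, and $\proc{trim}(v)$ lowers the term of $v$ by $q$. After $\proc{raise}(e)$, the terms of the vertices of $e$ are $0$. An insertion adds at most $fw$, and a cost change adds at most its absolute value. So trims remove weight at most $(f+1)\Gamma$.

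The instance starts and ends empty, so the total increase of the main weights equals their total decrease. Finally, each weight contributes to at most $f$ loads.
\end{proof}

We give each of the remaining operations at a vertex $v$ a \emph{size}:
\begin{center}
\begin{tabular}{ll}
\proc{recolor} starting at position $k$: & $c(v)b^{-(k-1)}$,\\
\proc{move} between depths $k$ and $k+1$, in either direction: & $c(v)b^{-k}$,\\
\proc{toggle}: & $h(v)+s(v)$,\\
a refresh of $\eta(v)$: & $y(v)$.
\end{tabular}
\end{center}

\begin{claim}\label{clm:sizes}
The total size of all these operations is $O^*(\Gamma)$. So is the total variation of the numbers $h(v,e)$.
\end{claim}
\begin{proof}
\emph{Recolorings.} The potential $\Psi$ starts at $0$ and grows only when a main weight grows, by at most $f^2L$ times the increase. Now apply Claims~\ref{clm:recolor} and~\ref{clm:motion}.

\emph{Moves.} Fix $v$ and $k$, and let $\beta:=\sigma b^{-k-1}/2$. Moves from $k$ to $k+1$ happen when $r(v)<\beta c(v)$. They alternate with moves back, which happen when $r(v)\ge2\beta c(v)$; the latter inequality also holds initially. At a move to $k+1$, the quantity $r(v)-2\beta c(v)$ has fallen from at least $0$ to below $-\beta c(v)$ since the preceding move back, or since the start. At a move back, $r(v)-\beta c(v)$ has risen from below $0$ to at least $\beta c(v)$ since the preceding move to $k+1$. Either way $v$ has had motion at least $\beta c(v)$ in between, which is $\sigma/(2b)$ times the size of the move. Summing over $v$ and the $L$ values of $k$ gives $O^*(\Gamma)$.

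It follows that the scales $s(v)$ have total variation $O^*(\Gamma)$. Apart from weight changes, $h(\cdot,e)$ changes only when a vertex $u\in e$ moves between depths $0$ and $1$. Such a move has size $c(u)$ and causes variation at most $2y(u)\le2c(u)$. This proves the second assertion.

\emph{Toggles.} When $v$ becomes a center, $h(v)-16bs(v)$ exceeds $h(v)/2\ge(h(v)+s(v))/4$. It was at most $0$ at the previous toggle of $v$, or at the start. When $v$ stops being a center, $h(v)-32bs(v)$ is at most $-16bs(v)\le-(h(v)+s(v))/2$. It was positive at the previous toggle. So the total size is at most four times the variation of all $h(v)$ and $32bs(v)$.

\emph{Refreshes.} The quantity $y(v)-\eta(v)c(v)$ is $0$ initially and after each refresh, and has absolute value at least $y(v)/2$ just before the next one. As $\eta(v)\le1$, the total size is at most twice the total motion.
\end{proof}

Say that $v$ is \emph{altered} in step $t$ if its prefix or its center bit after the step differs from that before the step. Write $r_t(v)$ for its residual after step $t$.

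\begin{claim}\label{clm:altered}
The sum of $r_{t-1}(v)+r_t(v)$, over all steps $t$ and all $v$ altered in step $t$, is $O^*(\Gamma)$.
\end{claim}
\begin{proof}
Let $k$ be the depth of $v$ before the step, so that $r_{t-1}(v)\le c_{t-1}(v)b^{-k}$. The first operation of the step that changes the prefix or the center bit of $v$ has size at least $c_t(v)b^{-k}$. Hence both residuals are at most this size plus twice the motion of $v$ in the step.
\end{proof}

\begin{claim}\label{clm:push}
The coarse weights have total variation $O^*(\Gamma)$. There are $O^*(\Gamma/w)$ toggles and resets.
\end{claim}
\begin{proof}
A toggle that creates a center has size at least $w$, and at least half of all toggles do so. This bounds the number of toggles.

While $v$ remains a center, the limit of $x_{v,e}$ changes by no more than $h(v,e)$ does, since $h(v,e)$ is a multiple of $q$ and $\kappa\le1$. When $v$ stops being a center in step $t$, it loses coarse weight at most $r_{t-1}(v)$. By Claims~\ref{clm:sizes} and~\ref{clm:altered}, enforcing the limits therefore removes weight $O^*(\Gamma)$ in total.

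Every other change of a coarse weight lowers $\sum_{v\text{ center}}|d(v)-q|$ by $q$. This sum grows only by the weight removed above, by the motion of centers, and by at most $r_t(v)+q$ for each new center. These amounts total $O^*(\Gamma)$.

A reset needs a toggle, a change of a main or coarse weight, a change in the set of lonely hyperedges, or a change of a key. Weights change by at least $q$ at a time. A hyperedge that starts or stops being lonely changes some $h(v,e)$ by at least $w$. A refresh of $\eta(u)$ affects at most $y(u)/w$ keys. So each kind of event occurs $O^*(\Gamma/w)$ times.
\end{proof}

\subsection{Pulses and Runtime}

We split the changes of the output costs into \emph{pulses}. Fix a step and a vertex $u$.
\begin{itemize}
\item If $u$ is a center neither before nor after the step, then $c'(u)$ changes by the change in $c(u)$ minus the change in $z(u)$. Each change of a main, coarse or fine weight on a hyperedge containing $u$ is a pulse at $u$.
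\item If $u$ is a center at exactly one of these two times, the whole change of $c'(u)$ is a single pulse.
\item If $u$ is a center at both times, $c'(u)$ does not change and there is no pulse.
\end{itemize}
The \emph{amplitude} of a pulse is the absolute value of the change; pulses of amplitude $0$ are ignored. A pulse of the first kind that is caused by a correction is \emph{secondary}. All other pulses are \emph{primary}.

\begin{lemma}\label{lem:cost}
There is a number $\Lambda=(fL)^{O(1)}$, independent of $w$ and $W$, such that:
\begin{enumerate}[label=(\roman*)]
\item there are at most $\Lambda\Gamma/w$ primary pulses, and their total amplitude is at most $\Lambda\Gamma$;
\item the output instance has volume at most $\Lambda\Gamma$;
\item the level performs at most $\Lambda(\Gamma/w+N)$ arithmetic and pointer operations, where $N$ is the number of cost changes in its input.
\end{enumerate}
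\end{lemma}
\begin{proof}
(i) Main and coarse weights have variation $O^*(\Gamma)$ and change by at least $q$ at a time. Each reset or removal of a fine weight changes at most two hyperedges, by at most $2q$ each. A pulse of the second kind needs a toggle and has amplitude at most $r_{t-1}(u)+r_t(u)$. Apply Claims~\ref{clm:motion}, \ref{clm:altered} and~\ref{clm:push}.

(ii) A correction changes $\varphi(v)$ by at most the change in $c(v)$ since $\varphi(v)$ was last set. So secondary pulses have total amplitude at most $f\Gamma$, and with (i) we get $\sum_t\|c'_t-c'_{t-1}\|_1=O^*(\Gamma)$.

A hyperedge that leaves $E'$ in step $t$ is either deleted from $E$ or contains an altered vertex. Hence $H_t$ together with the altered vertices meets all but at most one of these hyperedges. Since $c'_{t-1}\le r_{t-1}\le c_{t-1}$, Claim~\ref{clm:altered} bounds the total cost of these sets by $O^*(\Gamma)$.

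(iii) A change of one weight or one cost takes $O^*(1)$ operations, including the upkeep of labels and of the output. An operation of size $\xi$ at $v$ takes $O^*(1+\xi/w)$, for the following reasons.
\begin{itemize}
\item A recoloring from position $k$ involves only the pairs counted in $A_{k-1}(v)\le f\xi$. Only their hyperedges can change type.
\item A move between depths $0$ and $1$ involves at most $c(v)/w$ hyperedges. A move between $k\ge1$ and $k+1$ can change the type of a hyperedge only if it is monochromatic before or after the move. Such a hyperedge is counted in $A_k(v)$, and $A_k(v)\le f\xi$ because \proc{recolor} does not apply.
\item A toggle involves only active hyperedges at $v$, which weigh at most $h(v)+fs(v)$.
\item A refresh involves at most $y(v)/w$ hyperedges.
\end{itemize}
It remains to count the operations. There are $O^*(\Gamma/w)$ recolorings by Claims~\ref{clm:recolor} and~\ref{clm:sizes}. There are $O^*(\Gamma/w)$ toggles, resets, and changes of main and coarse weights by Claims~\ref{clm:motion} and~\ref{clm:push}. Each change of $c(v)$ or $y(v)$ leads to at most $L$ moves and one refresh at $v$. Each correction happens in a step in which the cost of its center changes.
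\end{proof}

\section{The $f$-Approximation Algorithm}

\subsection{A Chain of Levels}

From now on $c$ denotes the original costs, and subscripts index levels. Let $p:=\lceil6\log(2f)\rceil$, and let $\rho$ be the least power of two with
\[
\rho\ge\max\{2\Lambda,\ 2/\delta,\ 4^p\}.
\]
Then $64\le\rho\le(fL)^{O(1)}$. Put
\[
w_i:=2^{-\lceil\log n\rceil}\rho^i,\qquad W_i:=(2\rho/\delta)\,w_i\le\rho^2w_i,
\]
and let $D\le L$ be the least integer with $w_D>C$.

We run levels $0,\dots,D-1$, in this order after each update. Level $i$ has parameters $w_i,W_i$, input $(E_i,c_i)$, packing $z_i$, and output $(E_{i+1},c_{i+1})$. The instance $(E_0,c_0)$ is the original one, which is $w_0$-spread. Since $\delta W_i/2=w_{i+1}$, Lemma~\ref{lem:level}(i) shows that each $(E_i,c_i)$ is $w_i$-spread. In particular $E_D=\emptyset$.

Let $z:=\sum_i z_i$. The \emph{signature} of a vertex is the sequence $\lambda=(\lambda_0,\dots,\lambda_{D-1})$ of its labels, and $\mu(\lambda):=\prod_i\mu(\lambda_i)$. A center of one level has cost $0$, and hence label $*$, at all later levels. So at any time \emph{a vertex is a center of at most one level}. The \emph{window} of a signature is the window in its center label, or $0$ if it has none.

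\subsection{Choosing the Cover}

Let $B$ be the set of vertices with at least one label other than $*$. A \emph{class} is the set of all vertices of $B$ with a given signature. Let $P_0:=\emptyset$, and for $1\le g\le L$ let
\[
P_g:=\{u\notin B: z(u)\ge2^{-g}c(u)\}.
\]
Each signature other than $(*,\dots,*)$ defines an \emph{option}. If it has class $Q$ and window $g$, the option is the vertex set $(B\setminus Q)\cup P_g$, with
\[
\mathrm{gain}:=c(Q)-c(P_g),\qquad \mathrm{score}:=c(Q)/2-2c(P_g).
\]
There is also a \emph{null option}, the set $B$ itself, with gain and score $0$. Every option costs $c(B)$ minus its gain, and its gain is at least its score. Let $M\ge0$ be the largest score.

\begin{framed}
\noindent\textbf{Procedure \proc{select}.} Start with the null option. After each update, keep the current option if its gain is at least $M$. Otherwise switch to an option of score $M$. Output the current option.
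\end{framed}

We store the nonempty classes as lists, indexed by a search tree on signatures, with one heap of class costs for each window. We also store each $P_g$ as a list, with its cost. A change of a label or of a load $z(v)$ then takes $O^*(1)$ time, and so does \proc{select}. Membership in the output can be tested in $O^*(1)$ time, and the output can be listed in time linear in its size.

\section{The Analysis of the $f$-Approximation Algorithm}

\subsection{Feasibility and Approximation Ratio}

\begin{lemma}\label{lem:cover}
Every option is a cover.
\end{lemma}
\begin{proof}
Every hyperedge lies in $E_i\setminus E_{i+1}$ for some $i$. Apply Lemma~\ref{lem:level}(iii) to that level. In case (a), the hyperedge has two vertices of $B$ in different classes, and at most one of them is dropped.

In case (b), the center $v$ is in $B$, so we are done unless its class is dropped. In that event the option has window $g=g(v)$. The vertex $u$ has a different signature from $v$, so if $u\in B$ then $u$ is in the option. If $u\notin B$ then $u$ is not a center of any level, and
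\[
z(u)\ge\big(c(u)-c_i(u)\big)+2^{-g}c_i(u)\ge2^{-g}c(u).
\]
So $u\in P_g$.
\end{proof}

\begin{lemma}\label{lem:ratio}
The weights $z$ form a packing, and the output costs at most $z(V)\le f\cdot\OPT$.
\end{lemma}
\begin{proof}
Let $v$ have signature $\lambda$. Let $j$ be the level at which $v$ is a center, or $j=D-1$ if there is none. Then $c(v)-z(v)=c_j(v)-z_j(v)\ge0$, so $z$ is a packing. Multiplying the bounds of Lemma~\ref{lem:level}(ii) over levels $0,\dots,j$ gives
\begin{equation}\label{eq:unpaid}
c(v)-z(v)\le\mu(\lambda)c(v).
\end{equation}

Next we bound the total share of the signatures with a given window $g$, leaving out $(*,\dots,*)$. The labels $(g,\omega)$ have total share $2^{-g}\psi$, where
\[
\psi:=\sigma\sum_{k=1}^L(1+2/b)^k\le2\sigma L .
\]
Such a signature has a label $(g,\omega)$ in some coordinate, and labels $*$ or $(0,\omega')$ in all the others. So the total share of these signatures is at most
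\[
D\cdot2^{-g}\psi\,(1+\psi)^{D-1}\le2^{-g}\cdot4\sigma L^2\le\frac{2^{-g}}{4L}.
\]

Let $S:=z(V\setminus B)$. By the definition of $P_g$ we have $c(P_g)\le2^gS$. All scores are at most $M$, so a class with window $g\ge1$ costs at most $2M+4\cdot2^gS$, and a class with window $0$ costs at most $2M$. Summing~\eqref{eq:unpaid} class by class,
\[
c(B)-z(B)\le\frac1{4L}\Big(2M+\sum_{g=1}^L2^{-g}\big(2M+4\cdot2^gS\big)\Big)\le M+S.
\]
The output has gain at least $M$, so it costs at most $c(B)-M\le z(B)+S=z(V)$. Fact~\ref{fact:dual} finishes the proof.
\end{proof}

\subsection{The Runtime Analysis}

Let $\vol_i$ be the volume of the input of level $i$, and let $\Gamma_i:=\vol_i+W_iT$.

\begin{claim}\label{clm:volume}
For every level, $\Gamma_i\le2W_iT\le2\rho^2w_iT$.
\end{claim}
\begin{proof}
We have $\vol_0=0$. If $\vol_i\le W_iT$, then Lemma~\ref{lem:cost}(ii) gives $\vol_{i+1}\le2\Lambda W_iT\le W_{i+1}T$.
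\end{proof}

By Lemma~\ref{lem:cost}(i), there are therefore $(fL)^{O(1)}T$ primary pulses over all levels. Volume alone does not bound the number of secondary pulses, since their amplitudes can be tiny. The following lemma does; its proof is in Section~\ref{sec:corr}.

\begin{lemma}\label{lem:corr}
The total number of corrections, over all levels, is at most $L^{O(\log f)}\,T$.
\end{lemma}

We also need to bound the work of keeping the output as an explicit list.

\begin{claim}\label{clm:explicit}
Let $X$ be the number of pairs consisting of an update and a vertex whose signature or load $z(v)$ changes in that update. The output can be stored explicitly in additional time $O^*(CX)$.
\end{claim}
\begin{proof}
Call such a pair an \emph{event}. An event changes every gain by at most $2C$ and every score by at most $3C$. When \proc{select} switches to an option with class $Q$ and window $g$, its gain exceeds $M$ by $c(Q)/2+c(P_g)\ge K/2$, where $K:=|Q|+|P_g|$. (For the null option, $K=0$.) So at least $K/(10C)$ events occur before the next switch.

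Installing the option, maintaining it, and undoing it takes $O(K)$ list operations plus $O(1)$ for each event in its lifetime. We charge this work to those events. For the last option we use $K\le X$, which holds because $B$ and all $P_g$ start empty.
\end{proof}

\begin{theorem}\label{thm:main}
Let $f\ge2$. Consider $m$ sets with integer costs in $[1,C]$ over an initially empty universe that never has more than $n$ elements, each in at most $f$ sets. After $O(m)$ preprocessing time, a deterministic algorithm maintains a set cover of cost at most $f\cdot\OPT$ under any $T$ element insertions and deletions, in total time
\[
T\cdot\big(\log(4fnC)\big)^{O(\log f)}.
\]
It answers membership queries in time polynomial in $f$ and $\log(nC)$, and lists the cover in time linear in its size. The cover can be stored explicitly at the price of a factor $C$ in the update time; in particular, the bound above holds with an explicit cover in the unweighted case.
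\end{theorem}
\begin{proof}
Correctness follows from Lemmas~\ref{lem:cover} and~\ref{lem:ratio}. All vertices start in the same state, so the records of a vertex can be created when it first appears in a hyperedge. All weights and costs are multiples of $2^{-L-2}\delta w_0$, and every number used has $L^{O(1)}$ bits.

The input cost of a vertex at a level changes only if an earlier level makes a pulse at that vertex in the same step. Each correction makes fewer than $f$ secondary pulses. By Lemma~\ref{lem:corr} and the bound on primary pulses, each level thus receives $L^{O(\log f)}T$ cost changes; here we use $(fL)^{O(1)}\le L^{O(\log f)}$. By Lemma~\ref{lem:cost}(iii) and Claim~\ref{clm:volume}, the levels take total time $L^{O(\log f)}T$. This also bounds the number of changes of labels and loads, and hence the time for \proc{select} and the quantity $X$ in Claim~\ref{clm:explicit}.
\end{proof}

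For large $f$ we use the following result of Solomon and Uzrad~\cite{SU23}: for every sufficiently small constant $\eps>0$, a $((1+\eps)\ln n)$-approximate weighted set cover can be maintained deterministically in $O(f\log n)$ amortized update time. When $f\ge2\ln n$, this is an $f$-approximation. Using Theorem~\ref{thm:main} for smaller $f$, we obtain the result stated in the introduction.

\begin{theorem}\label{thm:allf}
For every $f\ge2$ and $C\le n^{O(1)}$, an $f$-approximate set cover can be maintained deterministically, in the sense of Theorem~\ref{thm:main}, in amortized update time
\[
\min\Big\{(\log n)^{O(\log f)},\ \ f\cdot2^{O((\log\log n)^2)}\Big\}.
\]
\end{theorem}

\section{Details of the Analysis of Corrections}\label{sec:corr}

We now prove Lemma~\ref{lem:corr}. Let $a:=\log\rho$, so that $2p\le a=O(L)$.

A pulse at $u$, made by level $i$ in some step, is \emph{absorbed at level $j>i$} if $u$ is a center of level $j$ after that step. A pulse is absorbed at no more than one level. The first claim says that a correction with a small tolerance sends its pulses far.

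\begin{claim}\label{clm:far}
Suppose a center $v$ of level $j$ with window $g$ makes a correction, and one of the resulting secondary pulses is absorbed at level $j'$. Then $G:=\log(w_{j'}/w_j)\ge\max\{a,\ g-3a\}$.
\end{claim}
\begin{proof}
We have $G\ge a$ because $j'>j$. All quantities below are taken after the step in question. The pulse is at a vertex $u\ne v$ of the target of $v$. By~\eqref{eq:window}, the main weights of level $j$ load $u$ by at most $2\eta(u)c_j(u)\le8\cdot2^{-g}c_j(u)$. Each of them is at least $w_j$, so
\[
\deg_{E_j}(u)\le8\cdot2^{-g}c_j(u)/w_j .
\]
The vertex $u$ is a center of level $j'$ and of no other level. It is deep there, so $z_{j'}(u)\ge c_{j'}(u)/2$. Since the sets $E_i$ are nested and level $i$ has weights at most $2W_i$,
\[
\frac{c_j(u)}2\le\sum_{i=j}^{j'}z_i(u)\le4W_{j'}\deg_{E_j}(u)\le32\rho^2\,2^{G-g}\,c_j(u).
\]
As $c_j(u)>0$ and $\rho\ge64$, this gives $2^G\ge2^g/\rho^3$.
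\end{proof}

We measure pulses by a function that decays very slowly for small arguments:
\[
\Phi(\xi):=\begin{cases}\big(a+\log(1/\xi)\big)^{-p}&\text{if }0<\xi\le1,\\ \xi\,a^{-p}&\text{if }\xi\ge1.\end{cases}
\]
This function is increasing. For $\xi<1$, the derivative of $\ln\Phi$ with respect to $\ln\xi$ is at most $p/(a\ln2)\le1$. So $\Phi(\xi)/\xi$ is non-increasing, and hence $\Phi$ is subadditive.

\begin{claim}\label{clm:decay}
If $\xi\ge2^{-g-2a}$ and $G\ge\max\{a,g-3a\}$, then $\Phi(2^{-G}\xi)\le\Phi(\xi)/(2f)$.
\end{claim}
\begin{proof}
Suppose $\xi\le1$ and let $J:=a+\log(1/\xi)$. Then $J\le g+3a\le G+6a\le7G$, so
\[
\frac{\Phi(2^{-G}\xi)}{\Phi(\xi)}=\Big(\frac{J}{J+G}\Big)^p\le\Big(\frac78\Big)^p\le\frac1{2f}.
\]
If $\xi\ge1$, then $\Phi(2^{-G}\xi)\le\xi\,\Phi(2^{-G})\le\xi(2a)^{-p}=2^{-p}\Phi(\xi)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:corr}]
Give a pulse of amplitude $\gamma$ the \emph{value} $\Phi(\gamma/w_j)$ if it is absorbed at level $j$, and the value $0$ if it is not absorbed. Let $Z_1$ and $Z_2$ be the total values of the primary and the secondary pulses. Both are finite. A pulse of amplitude $\gamma$ made by level $i$ has value at most $1+\gamma/w_i$. So Lemma~\ref{lem:cost}(i) and Claim~\ref{clm:volume} give $Z_1\le(fL)^{O(1)}T$.

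Consider a correction by a center $v$ of level $j$ with window $g$. Assign to it all pulses at $v$ that levels before $j$ made after the step of the previous reset or correction of $v$ at level $j$, up to and including the current step. The vertex $v$ was a center of level $j$ after each of these steps, so all these pulses are absorbed at level $j$. No pulse is assigned to two corrections.

Let $\xi w_j$ be the total amplitude of the assigned pulses. The original costs never change, so by induction on $j$, the change of $c_j(v)$ in a step is a signed sum of some of the pulses made at $v$ by earlier levels in that step. Hence $\xi w_j$ is at least the net change of $c_j(v)$ that triggered the correction. This has two consequences. First,
\[
\xi\ge\frac{\tau(v)}{2w_j}=\frac{2^{-g}\delta}{4}\ge2^{-g-2a}.
\]
Second, the correction changes $\varphi(v)$ by at most $\xi w_j$. It therefore makes at most $f-1$ secondary pulses, each of amplitude at most $\xi w_j$. By Claims~\ref{clm:far} and~\ref{clm:decay}, their total value is at most $\Phi(\xi)/2$. By subadditivity, the assigned pulses have total value at least $\Phi(\xi)$.

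Let $Z$ be the sum of $\Phi(\xi)$ over all corrections. We have shown that $Z\le Z_1+Z_2$ and $Z_2\le Z/2$, so $Z\le2Z_1$. Since $g\le L$, each correction contributes at least $\Phi(2^{-L-2a})=(L+3a)^{-p}$ to $Z$. The number of corrections is therefore at most
\[
2Z_1(L+3a)^p\le L^{O(\log f)}\,T. \qedhere
\]
\end{proof}

\end{document}
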